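\documentclass[11pt]{amsart}

\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{hyperref}
\hypersetup{colorlinks=true,citecolor=blue,linkcolor=blue,urlcolor=blue}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathcal{P}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ret}{ret}

\begin{document}

\title{A short proof of the sup-norm bound for ${\rm PGL}(4)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Blomer and Maga proved that an $L^2$-normalized Hecke-Maa{\ss} cusp form $F$ for ${\rm SL}_4(\Z)$, tempered at infinity and of Laplace eigenvalue $\lambda_F$, is $O(\lambda_F^{3/2-\delta})$ on compact sets for some $\delta>0$. We give a short proof. Its arithmetic part rests on Dirichlet's approximation theorem, a computation of traces, and the fact that a quadric contains at most two hyperplanes. The proof does not need temperedness, allows any $\delta<1/136$, and works without change for ${\rm SL}_n(\Z)$, $n\geq 3$, with a saving of order $n^{-2}$.
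\end{abstract}

\maketitle

\section{Introduction}

How much of its mass can an eigenfunction of high energy put near one point? For an $L^2$-normalized joint eigenfunction $F$ of the invariant differential operators on a locally symmetric space $X$ of rank $r$, local harmonic analysis gives a first answer \cite{Sa}. If $\lambda_F$ is the Laplace eigenvalue and $\Omega\subseteq X$ is compact, then
\begin{equation}\label{generic}
\|F|_\Omega\|_\infty\ll_\Omega \lambda_F^{(\dim X-r)/4}.
\end{equation}
For $X={\rm SL}_n(\Z)\backslash\mathcal H_n$, where $\mathcal H_n={\rm SL}_n(\R)/{\rm SO}(n)$, the exponent is $n(n-1)/8$. The set $\Omega$ cannot be omitted in general, since for large $n$ cusp forms exceed this bound high in the cusp \cite{BT}.

The sup-norm problem is to lower the exponent in \eqref{generic} for eigenfunctions of the Hecke operators. Iwaniec and Sarnak \cite{IS} did this for $n=2$ by amplification. In higher rank, the first results were those of Blomer and Pohl \cite{BP} for ${\rm Sp}(4)$, of Holowinsky, Nowland, Ricotta and Royer \cite{HNRR} for $n=3$, and of Blomer and Maga \cite{BM1} for $n=4$. Blomer and Maga \cite{BM2} then treated every $n$, and Marshall \cite{Ma} a large class of quasi-split groups. Gillman \cite{Gi} made the method of \cite{BM2} explicit and obtained a saving $\gg n^{-cn^6}$. Maga and Z\'abr\'adi \cite{MZ} refined that method over $\Z[i]$, and non-spherical forms on ${\rm GL}(n)$ were recently treated in \cite{BHMM2}.

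The aim of this note is a simple proof of the main theorem of \cite{BM1}. No step would become easier by putting $n=4$, so we keep $n$ general.

\begin{theorem}\label{thm1}
Let $n\geq 3$, and let $F$ be an $L^2$-normalized Hecke-Maa{\ss} cusp form for ${\rm SL}_n(\Z)$ with Laplace eigenvalue $\lambda_F$ and spectral parameters $(\mu_1,\dots,\mu_n)$. For every compact $\Omega\subseteq{\rm SL}_n(\Z)\backslash\mathcal H_n$ and every $\delta<\frac{1}{4(n^2+5n-2)}$ we have
$$\|F|_\Omega\|_\infty\ll_{\Omega,\delta}\ \lambda_F^{-\delta}\prod_{1\leq j<k\leq n}(1+|\mu_j-\mu_k|)^{1/2}\ \ll\ \lambda_F^{\frac{n(n-1)}{8}-\delta}.$$
In particular, $\|F|_\Omega\|_\infty\ll_{\Omega,\delta}\lambda_F^{3/2-\delta}$ for $n=4$ and every $\delta<1/136$.
\end{theorem}

This contains \cite[Theorem 1.1]{BM1}, without the assumption of the Ramanujan conjecture at infinity. It also contains the refinement stated after that theorem, because for $n=4$ the middle expression is $\ll\prod_{j<k}(1+|\mu_j-\mu_k|)^{1/2-\delta/3}$.

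No lemma of \cite{BM1} or \cite{BM2} is used. Apart from classical facts we quote one result, the decay bound \cite[Theorem 2]{BP} for spherical functions. It is a statement about real Lie groups with no arithmetic content, and it is also an input of \cite{BM1,BM2,Ma}.

\section{The method and its sources}

As in \cite{IS}, a bound for $F$ at a point $g$ follows once we know that few Hecke translates of $g$ come back very close to $g$. Such a return is a rational matrix $\gamma$ with
\begin{equation}\label{approx}
\gamma^\top Q\gamma\approx(\det\gamma)^{2/n}Q,
\end{equation}
where $Q$ is the positive definite real matrix attached to $g$.

In \cite{BM1} the amplifier is built from $n$ Hecke operators at each prime, by means of the Satake isomorphism and Kostka numbers. The solutions of \eqref{approx} are counted column by column, using bounds for integer points near conics, and an inclusion-exclusion argument supplies the final saving. The proof in \cite{BM2} uses the same amplifier, a double recursion over ranges of primes, heights in number fields and a Linnik-type theorem; the last of these is avoided in \cite{MZ}. The proof in \cite{Ma} uses complexity bounds for algebraic sets and estimates in Bruhat-Tits buildings. We need none of these tools.

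Our amplifier has two operators at each prime: the sum $T_p$ over sublattices of index $p$, and the operator $U_p$ obtained from $T_pT_p^*$ by removing its scalar term. For $n=3$ this is the choice of \cite{HRR,HNRR}. With it, every matrix that occurs has determinant $p/q$ or $1$. Three observations then finish the proof.

\begin{enumerate}
\item Returns of determinant $p/q$ that belong to disjoint pairs of primes are orthogonal under the trace pairing. There is room for only $n^2$ of them, so all such returns disappear when $O(1)$ primes are deleted.
\item Returns of determinant $1$ preserve \emph{exactly} a Dirichlet approximation $S$ to $Q$. We also delete the $O(1)$ primes of the amplifier that divide $\det S$.
\item For such a return the lattice $\gamma\Z^n$ is integral with respect to $S$. It suffices to count these lattices, and this is a question about one quadric over $\mathbb F_p$.
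\end{enumerate}

Several of the underlying ideas are due to others. Exchanging $Q$ for a rational form, and exploiting the irrationality of $(\det\gamma)^{2/n}$, come from \cite{BM2}. Deleting bad primes that depend on $g$, and then counting cosets locally, is the strategy of \cite{Ma}, which is the closest to ours. Dirichlet's theorem is applied to binary quadratic polynomials in \cite{BP}, and the integral lattices in (3) are Kneser's neighbours \cite{Kn}. Replacing the spectral expansion by positivity follows \cite{BHMM1,Ma}, and our test function is the one used in \cite{BrM,Ma}. What is new here, as far as we know, is the trace argument in (1), the remark that one application of Dirichlet's theorem achieves (2), and the elementary form of (3).

\section{Set-up}

Let $G={\rm SL}_n(\R)$, $K={\rm SO}(n)$ and $\Gamma={\rm SL}_n(\Z)$. Functions on $G$ are extended to ${\rm GL}_n^+(\R)$ so as to be invariant under positive scalars. We regard $F$ as a right $K$-invariant unit vector in $L^2(\Gamma\backslash G)$. We lift $\Omega$ to a compact subset of $G$ and fix a point $g$ in it. Implied constants depend only on $n$ and $\Omega$, and on $\varepsilon$ where it occurs.

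Let $\mathfrak a$ be the space of real diagonal matrices of trace zero, $W=S_n$ the Weyl group, and $\rho$ the half-sum of the positive roots. For $x\in K\exp(H)K$ with $H\in\mathfrak a$ put $\sigma(x)=\|H\|$, so that $\sigma(x^{-1})=\sigma(x)$. The spectral parameter $\mu\in\mathfrak a^*_{\mathbb C}$ of $F$ is normalized to be real in the tempered case. It always satisfies $\|\Im\mu\|\leq\|\rho\|$. We write
$$\nu=\Re\mu,\qquad \tau=1+\|\nu\|,\qquad D(\lambda)=\prod_{j<k}(1+|\lambda_j-\lambda_k|).$$
Then
\begin{equation}\label{sizes}
\lambda_F\asymp\tau^2,\qquad D(\mu)\asymp D(\nu)\ll\tau^{n(n-1)/2}.
\end{equation}

We recall the spherical Paley-Wiener theorem and inversion formula (\cite{Ga}, \cite[Ch.\ IV]{He}). Let $h$ be a $W$-invariant function on $\mathfrak a_{\mathbb C}^*$ which is the Fourier transform of a smooth function supported in the ball of radius $R$ in $\mathfrak a$. Let $\varphi_\lambda$ be the elementary spherical function. Then, for a suitable normalization of $d\lambda$,
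$$k_h(x)=\int_{\mathfrak a^*}h(\lambda)\varphi_\lambda(x)\frac{d\lambda}{|\mathbf c(\lambda)|^2}$$
is smooth, bi-$K$-invariant and supported in $\sigma(x)\leq R$. It satisfies $F*k_h=h(\mu)F$ and $k_h*k_h=k_{h^2}$. If $h$ is real on $\mathfrak a^*$, then $k_h(x^{-1})=\overline{k_h(x)}$. For $\lambda\in\mathfrak a^*$ and $\sigma(x)\leq R$ we have
\begin{equation}\label{BP}
|\mathbf c(\lambda)|^{-2}\ll D(\lambda),\qquad \varphi_\lambda(x)\ll_R(1+\|\lambda\|\sigma(x))^{-1/2}.
\end{equation}
The first bound comes from the Gindikin-Karpelevich formula, and the second is \cite[Theorem 2]{BP}.

Fix a function $\psi$ which is the Fourier transform of an element of $C_c^\infty(\mathfrak a)$, is non-negative on $\mathfrak a^*$, and has $\psi(0)=2$. Its gradient is bounded on the tube $\|\Im\lambda\|\leq\|\rho\|$. Replacing $\psi(\lambda)$ by $\psi(c\lambda)$ with a small constant $c>0$, we may therefore assume that $|\psi(\lambda)-\psi(\Re\lambda)|\leq 1/n!$ on this tube. Put
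$$h(\lambda)=\sum_{w\in W}\psi(w\lambda-\nu),\qquad k=k_h,\qquad f=k*k.$$
Since $h(\nu)\geq2$ and $|h(\mu)-h(\nu)|\leq 1$, we have $|h(\mu)|\geq1$. The support of $f$ lies in a compact set independent of $F$. On this set, \eqref{BP} and $W$-invariance give
\begin{equation}\label{decay}
f(x)\ll\int_{\mathfrak a^*}\frac{\psi(\lambda-\nu)^2D(\lambda)}{(1+\|\lambda\|\sigma(x))^{1/2}}\,d\lambda\ll\frac{D(\mu)}{(1+\tau\sigma(x))^{1/2}}.
\end{equation}
In the last step, replacing $D(\lambda)$ by $D(\nu)$ and $\|\lambda\|$ by $\tau$ costs a fixed power of $1+\|\lambda-\nu\|$, which the rapid decay of $\psi$ absorbs.

Finally let
$$\Phi(x)=\sum_{\gamma\in\Gamma}k(g^{-1}\gamma x),$$
a smooth, compactly supported function on $\Gamma\backslash G$. Unfolding shows that
\begin{equation}\label{unfold}
\langle\phi,\Phi\rangle=\int_G\phi(y)k(y^{-1}g)\,dy=(\phi*k)(g)
\end{equation}
for every continuous $\phi$ on $\Gamma\backslash G$. In particular,
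\begin{equation}\label{lower}
|\langle F,\Phi\rangle|=|h(\mu)F(g)|\geq|F(g)|.
\end{equation}

\section{Hecke operators}

By a \emph{lattice} we mean a subgroup $\Lambda=\gamma_\Lambda\Z^n$ of $\Q^n$ with $\gamma_\Lambda\in{\rm GL}_n^+(\Q)$. The coset $\gamma_\Lambda\Gamma$ is determined by $\Lambda$, and $\det\gamma_\Lambda$ is the covolume of $\Lambda$. A finitely supported function $b\geq0$ on lattices defines a Hecke operator $B$ and its degree by
$$(B\phi)(x)=\sum_\Lambda b(\Lambda)\phi(\gamma_\Lambda^{-1}x),\qquad \deg B=\sum_\Lambda b(\Lambda).$$
We call $b(\Lambda)$ the multiplicity of $\Lambda$ in $B$.

For a prime $p$, let $T_p$ be the sum over the sublattices of index $p$ in $\Z^n$. Its adjoint $T_p^*$ is the sum over the lattices that contain $\Z^n$ with index $p$. Both have degree $d_p=1+p+\dots+p^{n-1}$. Products of Hecke operators count chains of lattices. For instance, the multiplicity of $\Lambda$ in $T_pT_q^*$ is the number of chains $\Z^n\supset N\subset\Lambda$ with indices $p$ and $q$.

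Two lattices $\Lambda,\Lambda'$ are \emph{$p$-neighbours} if $\Lambda\cap\Lambda'$ has index $p$ in each of them. They then have the same covolume, each has index $p$ in $\Lambda+\Lambda'$, and $p\Lambda\subset\Lambda'$, $p\Lambda'\subset\Lambda$. Let $U_p$ be the sum over the $p$-neighbours of $\Z^n$. In a chain as above with $q=p$, either $\Lambda=\Z^n$, or $\Lambda$ is a $p$-neighbour of $\Z^n$ and $N=\Lambda\cap\Z^n$. Hence
\begin{equation}\label{hecke}
T_pT_p^*=U_p+d_p.
\end{equation}
In particular $U_p$ is self-adjoint and $\deg U_p\leq d_p^2$. The eigenvalues $t_p$ and $u_p$ of $T_p$ and $U_p$ on $F$ satisfy $|t_p|^2=u_p+d_p$. Thus $|t_p|^2\geq d_p/2$ or $|u_p|\geq d_p/2$, and in both cases
\begin{equation}\label{big}
\frac{|t_p|}{d_p^{1/2}}+\frac{|u_p|}{d_p}\geq\frac12.
\end{equation}

Let $0<\eta<1$ be a parameter. We call $\gamma\in{\rm GL}_n^+(\Q)$ a \emph{return} if $\sigma(g^{-1}\gamma g)\leq\eta$. A return satisfies
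\begin{equation}\label{return}
(\det\gamma)^{-1/n}g^{-1}\gamma g\in K+O(\eta).
\end{equation}
Let $\ret B$ be the total multiplicity in $B$ of the lattices that can be written as $\gamma\Z^n$ with $\gamma$ a return.

\begin{lemma}\label{geometric}
For every $B$ as above,
$$\langle B\Phi,\Phi\rangle\ll D(\mu)\bigl(\ret B+(\tau\eta)^{-1/2}\deg B\bigr).$$
\end{lemma}

\textbf{Proof.} The operator $B$ commutes with convolution on the right, so \eqref{unfold} gives
$$\langle B\Phi,\Phi\rangle=\bigl(B(\Phi*k)\bigr)(g)=\sum_\Lambda b(\Lambda)\sum_{\gamma\in\gamma_\Lambda\Gamma}f(g^{-1}\gamma^{-1}g).$$
If $\gamma$ and $\gamma'$ give non-zero terms in the same inner sum, then $\gamma^{-1}\gamma'$ lies in $\Gamma$ and in a compact set depending only on $\Omega$. So each inner sum has $O(1)$ non-zero terms. By \eqref{decay} every term is $O(D(\mu))$, and it is $O(D(\mu)(\tau\eta)^{-1/2})$ unless $\gamma$ is a return. \qed

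\section{Two diophantine lemmas}

From now on $L$ is sufficiently large in terms of $n$ and $\Omega$, and
\begin{equation}\label{eta}
X=\lceil L^2\log L\rceil,\qquad \eta=X^{-n(n+1)/2}.
\end{equation}
Both lemmas use the fact that $x^{-1}=x^\top+O(\eta)$ for $x\in K+O(\eta)$.

Call a pair $(p,q)$ of distinct primes in $(L,2L]$ \emph{linked} if there is a return $\gamma$ of determinant $p/q$ such that $q\gamma$ and $p\gamma^{-1}$ are integral.

\begin{lemma}\label{traces}
There is a set of at most $2n^2$ primes that contains a member of every linked pair.
\end{lemma}

\textbf{Proof.} Take a maximal family $(p_1,q_1),\dots,(p_t,q_t)$ of linked pairs in which all $2t$ primes are distinct, and let $\gamma_1,\dots,\gamma_t$ be corresponding returns. By maximality, every linked pair contains one of these primes. So it suffices to show $t\leq n^2$.

For $i\neq j$ put $\gamma=\gamma_i\gamma_j^{-1}$, $a=p_iq_j$ and $b=q_ip_j$. Then $\det\gamma=a/b$, and the matrices $b\gamma$ and $a\gamma^{-1}$ are integral. By \eqref{return}, the matrix $x=(b/a)^{1/n}g^{-1}\gamma g$ lies in $K+O(\eta)$. Hence $\tr x$ and $\tr x^{-1}$ are bounded and differ by $O(\eta)$. Taking $n$-th powers, we get
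$$\frac ba(\tr\gamma)^n-\frac ab(\tr\gamma^{-1})^n\ll\eta.$$
The left side lies in $(ab)^{-n}\Z$. Since $(ab)^n\ll L^{4n}$ and $\eta=o(L^{-4n})$ for $n\geq3$, it vanishes. If $\tr\gamma\neq0$, it follows that $(a/b)^2$ is the $n$-th power of a rational number. This is impossible, because its $p_i$-adic valuation is $2$ and $n\geq 3$.

Thus $\tr(\gamma_i\gamma_j^{-1})$ is $0$ for $i\neq j$, and it is $n$ for $i=j$. The matrices $\gamma_1,\dots,\gamma_t$ are therefore linearly independent, and $t\leq n^2$. \qed

\begin{lemma}\label{dirichlet}
There is a symmetric integral matrix $S$ with $0<\det S\leq L^{O(1)}$ that has the following property. If $\gamma$ is a return of determinant $1$, and $m\gamma$ and $m\gamma^{-1}$ are integral for some positive integer $m\leq4L^2$, then $\gamma^\top S\gamma=S$.
\end{lemma}

\textbf{Proof.} Let $Q$ be the scalar multiple of $g^{-\top}g^{-1}$ whose upper left entry is $1$. It lies in a fixed compact set of positive definite matrices. Apply Dirichlet's theorem on simultaneous approximation to the other $s=n(n+1)/2-1$ entries on and above the diagonal. This gives an integer $1\leq u\leq X^s$ and a symmetric integral matrix $S$ with
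$$S=uQ+O(1/X).$$
For large $L$ the matrix $S$ is positive definite, and $\det S\ll X^{ns}$.

Let $\gamma$ and $m$ be as in the statement. By \eqref{return}, $\gamma$ and $\gamma^{-1}$ are bounded and $\gamma^\top Q-Q\gamma^{-1}\ll\eta=X^{-s-1}$. Hence
$$m(\gamma^\top S-S\gamma^{-1})\ll L^2\Bigl(u\eta+\frac1X\Bigr)\ll\frac{L^2}{X}\leq\frac1{\log L}.$$
The left side is an integral matrix, so it is zero. \qed

\section{The amplification}

Fix $S$ as in Lemma \ref{dirichlet}. Let $\PP$ be the set of primes in $(L,2L]$ that do not divide $2\det S$ and are not in the set of Lemma \ref{traces}. This set depends on $g$. However, only $O(1)$ primes have been deleted, so $|\PP|\asymp L/\log L$ uniformly.

For any vectors $v_p\in L^2(\Gamma\backslash G)$ we have
$$\Bigl(\sum_{p\in\PP}|\langle F,v_p\rangle|\Bigr)^2\leq\sum_{p,q\in\PP}|\langle v_q,v_p\rangle|.$$
This is the Cauchy-Schwarz inequality for $F$ and $\sum_p c_pv_p$, with suitable $c_p$ of modulus $1$. We apply it once with $v_p=d_p^{-1/2}T_p^*\Phi$ and once with $v_p=d_p^{-1}U_p\Phi$, and add the results. By \eqref{lower} and \eqref{big},
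$$|\PP|^2|F(g)|^2\ll\sum_{p,q\in\PP}\Bigl(\frac{|\langle T_pT_q^*\Phi,\Phi\rangle|}{L^{n-1}}+\frac{|\langle U_pU_q\Phi,\Phi\rangle|}{L^{2n-2}}\Bigr).$$
Since $\deg(T_pT_q^*)\ll L^{2n-2}$ and $\deg(U_pU_q)\ll L^{4n-4}$, Lemma \ref{geometric} gives
\begin{equation}\label{amplified}
\frac{|F(g)|^2}{D(\mu)}\ll\frac{L^{2n-2}}{(\tau\eta)^{1/2}}+\frac1{|\PP|^2}\sum_{p,q\in\PP}\Bigl(\frac{\ret(T_pT_q^*)}{L^{n-1}}+\frac{\ret(U_pU_q)}{L^{2n-2}}\Bigr).
\end{equation}
The last section proves the following bounds.

\begin{lemma}\label{counting}
For distinct $p,q\in\PP$ we have
\begin{align*}
\ret(T_pT_q^*)&=0, & \ret(T_pT_p^*)&\ll L^{n-1},\\
\ret(U_pU_q)&\ll L^{2n-4}, & \ret(U_p^2)&\ll L^{2n-2}.
\end{align*}
\end{lemma}

By this lemma, the terms $p=q$ contribute $O(1/|\PP|)$ to \eqref{amplified}, and the terms $p\neq q$ contribute $O(L^{-2})$. With \eqref{eta} we obtain
$$\frac{|F(g)|^2}{D(\mu)}\ll L^{\varepsilon}\Bigl(\frac{L^{2n-2+n(n+1)/2}}{\tau^{1/2}}+\frac1L\Bigr).$$
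Choose $L=L_0\tau^{1/(n^2+5n-2)}$, where $L_0$ is a large constant depending on $n$ and $\Omega$. Then
$$|F(g)|^2\ll D(\mu)\,\tau^{-\frac{1}{n^2+5n-2}+\varepsilon},$$
and Theorem \ref{thm1} follows from \eqref{sizes}.

\section{Counting lattices}

It remains to prove Lemma \ref{counting}. Equip $\Q^n$ with the bilinear form $x^\top Sy$. The lattice $\gamma\Z^n$ has Gram matrix $\gamma^\top S\gamma$, of determinant $(\det\gamma)^2\det S$. Let $p\in\PP$, so that $p\nmid 2\det S$. Call a lattice \emph{$p$-integral} if no entry of its Gram matrix has $p$ in the denominator. This property does not depend on the basis, and it passes to sublattices.

\begin{lemma}\label{two}
A lattice $M$ that is not $p$-integral has at most two $p$-integral sublattices of index $p$.
\end{lemma}

\textbf{Proof.} Let $p^e$, $e\geq1$, be the highest power of $p$ in a denominator of the Gram matrix of $M$. As $p$ is odd, $x\mapsto p^ex^\top Sx\bmod p$ is a non-zero quadratic form on $M/pM\cong\mathbb F_p^n$. If $N\subset M$ is $p$-integral of index $p$, this form vanishes on the hyperplane $N/pM$, so it is divisible by the linear form defining that hyperplane. A non-zero quadratic form has at most two linear factors up to scalars. \qed

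\begin{lemma}\label{neighbours}
A lattice $\Lambda$ of covolume $1$ has $O(p^{n-2})$ $p$-neighbours that are $p$-integral. If $\Lambda$ is not $p$-integral, it has at most four.
\end{lemma}

\textbf{Proof.} Let $\Lambda'$ be a $p$-integral $p$-neighbour of $\Lambda$.

Suppose first that $\Lambda$ is $p$-integral. Pick $y\in\Lambda'\setminus\Lambda$ and put $x=py\in\Lambda\setminus p\Lambda$. The lattice $M=\Lambda+\Lambda'=\Lambda+\Z y$ is determined by the line through $x$ in $\Lambda/p\Lambda$. This line is isotropic, since $x^\top Sx=p^2y^\top Sy\equiv0\pmod p$. The quadratic form on $\Lambda/p\Lambda$ is non-zero because $p\nmid2\det S$. It therefore has at most $2p^{n-1}$ zeros, which leaves $O(p^{n-2})$ choices for $M$. The Gram determinant of $M$ is $p^{-2}\det S$, so $M$ is not $p$-integral. By Lemma \ref{two}, each $M$ comes from at most two $\Lambda'$.

Now suppose that $\Lambda$ is not $p$-integral. By Lemma \ref{two} there are at most two choices for $N=\Lambda\cap\Lambda'$. Pass to dual lattices with respect to $S$, which inverts Gram matrices. The dual of $\Lambda'$ is $p$-integral, because $\Lambda'$ is $p$-integral with Gram determinant $\det S$ prime to $p$. It has index $p$ in the dual of $N$. The latter has Gram determinant $(p^2\det S)^{-1}$, so it is not $p$-integral. By Lemma \ref{two} again, each $N$ comes from at most two $\Lambda'$. \qed

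\medskip

\textbf{Proof of Lemma \ref{counting}.} If $\gamma\Z^n$ occurs in $T_pT_q^*$, there is a chain $\Z^n\supset N\subset\gamma\Z^n$ with indices $p$ and $q$. Hence $\det\gamma=p/q$, and $q\gamma$ and $p\gamma^{-1}$ are integral. No pair of primes in $\PP$ is linked, so $\gamma$ is not a return. Thus $\ret(T_pT_q^*)=0$.

Next suppose that $\Lambda=\gamma\Z^n$ occurs in $U_p$, $U_pU_q$ or $U_p^2$. Then $\det\gamma=1$, and $m\gamma$ and $m\gamma^{-1}$ are integral for $m=p$, $pq$ or $p^2$, respectively. If $\gamma$ is a return, Lemma \ref{dirichlet} shows that $\Lambda$ has Gram matrix $S$. So it suffices to count, with multiplicity, the $\Lambda$ that are integral at every prime.

By \eqref{hecke} and Lemma \ref{neighbours},
$$\ret(T_pT_p^*)\leq d_p+O(p^{n-2})\ll L^{n-1}.$$

For $U_pU_q$ we count pairs $(\Lambda_1,\Lambda)$, where $\Lambda_1$ is a $p$-neighbour of $\Z^n$ and $\Lambda$ is an integral $q$-neighbour of $\Lambda_1$. Since $q\Lambda_1\subset\Lambda$, the lattice $\Lambda_1$ is $p$-integral. Lemma \ref{neighbours}, applied at $p$ and then at $q$, gives
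$$\ret(U_pU_q)\ll p^{n-2}q^{n-2}\ll L^{2n-4}.$$

For $U_p^2$ we count the same pairs with $p$ in place of $q$. Those in which $\Lambda_1$ is $p$-integral number $O(p^{2n-4})$ as before. There are at most $d_p^2$ other lattices $\Lambda_1$, and by Lemma \ref{neighbours} each of them admits at most four $\Lambda$. Hence
$$\ret(U_p^2)\ll p^{2n-4}+d_p^2\ll L^{2n-2}.$$
This proves Lemma \ref{counting}, and with it Theorem \ref{thm1}. \qed

\end{document}
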